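\documentclass{amsbook}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{section}{chapter}
\numberwithin{equation}{section}

\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\const}{{\rm const}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\db}{\bar\partial}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{Conformal Invariance of the $\varphi^4_2$ Model at its Critical Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frontmatter

\begin{abstract}
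In 1970 Polyakov \cite{Po} proposed that the correlations at a critical point are conformally covariant at large distances. We prove this for the $\varphi^4_2$ model on the Euclidean plane. More precisely, we show that at its critical point
\begin{itemize}
\item[$i.)$] there is no long range order;
\item[$ii.)$] the critical exponent $\eta$ exists and is positive: the two-point function satisfies $G(Rx)/G(R)\to|x|^{-\eta}$ as $R\to\infty$;
\item[$iii.)$] the rescaled Schwinger functions form a relatively compact family, and all its limit points are \emph{M\"obius covariant} and \emph{non-Gaussian};
\item[$iv.)$] the limit points obey the Ward identities and the Belavin--Polyakov--Zamolodchikov equations of a \emph{unitary representation of the Virasoro algebra}. Its central charge is $1-\frac{6}{m(m+1)}$ for some integer $m\ge3$, and its lowest weight is $\eta/4$. In particular, $\eta$ is rational.
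\end{itemize}
The Ising values $m=3$ and $\eta=1/4$ are expected. We do not prove them.
\end{abstract}

\maketitle
\tableofcontents

\chapter*{List of Symbols}

\noindent{\bf Euclidean fields}\smallskip

$\mu_a$, $\langle\,\cdot\,\rangle$ \hfill the $\varphi^4_2$ measure and its expectation

$S_n$, $G$ \hfill Schwinger functions, two-point function

$F(z)$, $F_\theta$, $F^\dagger$ \hfill translated, rotated and reflected random variable

$\Phi$, $\cT$, $\Theta$ \hfill regularised field, stress-energy tensor, its trace

\medskip\noindent{\bf Operators}\smallskip

$P_\pm$, $H=P_++P_-$ \hfill light-like momenta, Hamiltonian

$U_t$, $E$ \hfill boosts, projection onto $\ker P_-$

$\wh F$, $F[\alpha,\beta]$ \hfill the form and the damped operator associated to $F$

$L_n$ \hfill Virasoro generators

\chapter*{Preface}

The $\varphi^4_2$ model has been under mathematical control for half a century \cite{GJ,Si}. Glimm, Jaffe and Spencer \cite{GJS} proved that it has a phase transition, and McBryan and Rosen \cite{MR} showed that the mass tends to zero at a critical point. At this point the model is believed to be described, at large distances, by a conformal field theory \cite{Po,BPZ}. As far as we know, neither conformal covariance nor the existence of the exponent $\eta$ has been established. Even the absence of long range order at the critical point was obtained in \cite{MR} only in three dimensions.

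For the nearest neighbour Ising model, conformal covariance of the spin correlations is a theorem of Chelkak, Hongler and Izyurov \cite{CHI}. The energy correlations of \emph{small} perturbations of that model have been controlled by renormalisation group methods \cite{GGM,AGG}, and for finite range ferromagnets the boundary correlations are asymptotically Pfaffian \cite{ADTW}. The critical $\varphi^4_2$ model has no known exact solution and no small parameter.

In physics there is a well-known argument which needs neither. The $c$-theorem of Zamolodchikov \cite{Za} (see also \cite{Pc,CFL}) suggests that the stress-energy tensor becomes holomorphic at large distances, with a central charge below the ultraviolet value $1$. According to L\"uscher and Mack \cite{LM} it then generates a Virasoro algebra, and the classification of Friedan, Qiu and Shenker \cite{FQS} applies. We follow this plan. The work lies in what it takes for granted: the scaling limit has to exist, the field must not degenerate in it, and the stress-energy tensor has to be regular at infinity.

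Our starting point is the method by which Barata, J\"akel and Mund \cite{BJM} treat the ${\mathscr P}(\varphi)_2$ model on de Sitter space. They turn Euclidean rotations into unitary boosts, using the local symmetric semigroups of Fr\"ohlich \cite{Fr} and of Klein and Landau \cite{KL}, and they express the generators through the stress-energy tensor. We use the boosts as a source of \emph{estimates}. A boost stretches one light-like direction and contracts the other. It therefore converts a bound at unit scale on an observable of spin $s$ into a bound of order $R^{-|s|}$ at every scale $R$ (Corollary~\ref{spin}). For the stress-energy tensor this is the correct order, and compactness follows. For spin one the bound can be improved: if it were sharp, a chiral current would emerge, and the Sugawara construction would force $c\ge1$ (Theorem~\ref{nocurrent}). This improvement removes the two remaining obstacles.

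The main result is Theorem~\ref{main}. It leaves two questions open. We do not determine the integer $m$ and the entry of the Kac table which occur. And for $n\ge4$ we obtain convergence of the $n$-point functions only along subsequences, although $c$ and $\eta$ do not depend on the subsequence.

\mainmatter

\part{Euclidean Quantum Fields}

\chapter{The Critical Measure}

\section{Local random variables}

We identify $\mathbb R^2$ with $\mathbb C$; the real part is the Euclidean time. The complex derivatives are $\partial,\db$, and $D_r=\{|z|<r\}$. By $\|\cdot\|_p$ we denote the $L^p$-norm of the \emph{Gaussian} measure with covariance $C=(-\Delta+1)^{-1}$. For a polynomial $Q$ we write $Q(x)={:}Q(\varphi(x)){:}_C$ and $Q(f)=\int f(x)Q(x)\,\dd x$.

\begin{definition}
A \emph{local variable} in a bounded open set $\mathcal O$ is a $\|\cdot\|_2$-limit of polynomials of bounded degree in the $\varphi(f)$, $f\in C_0^\infty(\mathcal O)$. We denote by $F(z)$ its translate by $z$, by $F_\theta$ its image under the rotation by $\theta$, and by $F^\dagger$ the complex conjugate of its image under $z\mapsto-\bar z$. It has \emph{spin} $s$ if $F_\theta=\e^{is\theta}F$.
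\end{definition}

Note that $F$ and $F^\dagger$ have the same spin. For bounded degree all norms $\|\cdot\|_p$, $1\le p<\infty$, are equivalent, and the derivative $\nabla_u$ in a direction $u\in H^1(\mathbb R^2)$ is a bounded operator. As the kernel of $C$ lies in every $L^p$, $p<\infty$, Wick's theorem and H\"older's inequality give, for $q>1$ and $w$ supported in a fixed compact set,
\begin{equation}\label{graph}
\Bigl\|\int w(x_1,\dots,x_n)\,Q_1(x_1)\cdots Q_n(x_n)\,\dd x\Bigr\|_2\le\const\,\|w\|_{L^q}\;.
\end{equation}
This bound is uniform if some of the fields are mollified, and the mollifiers can be removed in $\|\cdot\|_2$ (see \cite[Chapter 8]{GJ}).

\section{The interacting measure}

Fix $\lambda>0$ and set $V(\varphi)=\lambda\varphi^4+\frac a2\varphi^2$, $a\in\mathbb R$. Let $\mu_a$ be the infinite volume measure for the interaction $V$, constructed with half-Dirichlet boundary conditions. Its expectation is $\langle\,\cdot\,\rangle$ and its Schwinger functions are $S_n$. We put $G(x)=S_2(0,x)$ and $\chi(a)=\int G$. The following known facts are all we need about~$\mu_a$.

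\begin{theorem}\label{known}\quad
\begin{itemize}
\item[$i.)$] {\rm(\cite[Chapters 11, 12]{GJ}, \cite[Chapter VIII]{Si}.)} The measure $\mu_a$ is even and satisfies the Osterwalder--Schrader axioms, except possibly clustering. Clustering holds if $G$ tends to zero at infinity. The Schwinger functions are non-negative, increase with the volume and decrease with $a$.
\item[$ii.)$] {\rm(Gaussian inequality \cite{Ne}.)} $S_{2n}\le\sum_{\rm pairings}\prod G(x_i-x_j)$.
\item[$iii.)$] {\rm(Integration by parts \cite[Chapter 12]{GJ}.)} For polynomials $F$ and $u\in C_0^\infty$,
\[ \langle\nabla_uF\rangle=\bigl\langle F\,\bigl[\varphi((-\Delta+1)u)+V'(u)\bigr]\bigr\rangle\;. \]
\item[$iv.)$] {\rm(Multiple reflection bound\footnote{This is the chessboard estimate, combined with the Schwarz inequality, the linear lower bound and the checkerboard estimate \cite{GRS} for the Gaussian measure.} \cite{FS}, \cite[Chapters 10, 12]{GJ}.)} For every square grid there are $p,A<\infty$, locally uniform in $a$, such that for functions $F_i$ of the field in distinct squares
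\[ \bigl\langle|F_1\cdots F_n|\bigr\rangle\le\prod_iA\,\|F_i\|_p\;. \]
\item[$v.)$] {\rm(\cite{GJS}, \cite{GJ74}, \cite[Chapters 16--18]{GJ}.)} The number $a_c\doteq\inf\{a\mid\chi(a)<\infty\}$ is finite, and\footnote{In finite volume the Lebowitz inequality gives $-\partial_aG(x,y)\le\int G(x,z)G(z,y)\,\dd z$. Hence the set $\{\chi<\infty\}$ is open.} $\chi(a_c)=\infty$.
\end{itemize}
\end{theorem}

We call $a_c$ the \emph{critical point}. Interchanging the suprema over the volume and over $a$ shows that $G$ at $a_c$ is the increasing limit of $G$ as $a\downarrow a_c$. From now on $a\in[a_c,a_c+1]$, and all estimates are uniform in $a$. By $iv.)$, local variables belong to every $L^p(\mu_a)$, $p<\infty$, and $iii.)$ extends to them.

\section{The regularised field}

We write $F\simeq F'$ if $\langle FX\rangle=\langle F'X\rangle$ for all local variables $X$ outside a disc in which $F$ and $F'$ are localised. Fix a real radial $\psi\in C_0^\infty(D_{1/4})$ which equals $1$ on $D_{1/8}$. For $0<\epsilon\le1$ set
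\[ k_\epsilon(z)\doteq C(z)\psi(z/\epsilon)\;,\quad\rho_\epsilon\doteq\delta-(-\Delta+1)k_\epsilon\;,\quad\Phi_\epsilon\doteq\rho_\epsilon*\varphi-k_\epsilon*V'\;, \]
and $\Phi=\Phi_1$, $k=k_1$. The function $\rho_\epsilon$ is smooth, and $\partial k_\epsilon\in L^q$ for $q<2$. By \eqref{graph}, $\Phi_\epsilon(0)$ and $\partial\Phi_\epsilon(0)$ are local variables in $D_{\epsilon/4}$. They have spin $0$ and $1$, respectively. Integration by parts with $u=k_\epsilon*f$ reads
\begin{equation}\label{ibp}
\langle F\varphi(f)\rangle=\langle F\Phi_\epsilon(f)\rangle+\langle\nabla_{k_\epsilon*f}F\rangle\;.
\end{equation}
In particular, $S_n(x_1,\dots,x_n)=\langle\Phi(x_1)\cdots\Phi(x_n)\rangle$ if all $|x_i-x_j|\ge1$. Moreover, $k=C$ on $D_{1/8}$. So if $f$ and the Wick monomial $F$ are localised in $D_{1/16}$, then
\begin{equation}\label{wickibp}
{:}\varphi(f)F{:}\;\simeq\;\Phi(f)\,F\;.
\end{equation}

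\chapter{The Osterwalder--Schrader Reconstruction}

\section{Operators associated to local variables}

For local variables $Y$ in $\{\Re z>0\}$, let $\cV Y$ be the corresponding vector in the physical Hilbert space $\cH$. Thus $(\cV Y,\cV Y')=\langle Y^\dagger Y'\rangle$ and $\Omega=\cV1$. By the spectrum condition there are commuting operators $P_\pm\ge0$ with
\[ \cV Y(z)=\e^{-zP_+-\bar zP_-}\cV Y\;,\qquad\Re z\ge0\;. \]
We put $H=P_++P_-$ and denote the spectral variables of $(P_+,P_-)$ by $(p,q)$. A \emph{form} is a sesquilinear form on the vectors of bounded energy. For a form $O$ we write
\[ O(z)=\e^{-zP_+-\bar zP_-}O\,\e^{zP_++\bar zP_-}\;,\qquad O[\alpha,\beta]=\e^{-\alpha P_+-\beta P_-}O\,\e^{-\alpha P_+-\beta P_-}\;. \]

Let $F$ be a local variable in $D_r$, and let $B\,\cV Y=\cV(F(r)Y(2r))$. The formal adjoint of $B$ is the same expression with $F^\dagger$ in place of $F$. Iteration of the Schwarz inequality gives
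\begin{equation}\label{chain}
\|B\|=\sup_Y\,\limsup_{n\to\infty}\,\bigl(\cV Y,(B^*B)^n\cV Y\bigr)^{1/2n}\;.
\end{equation}
The scalar product is the expectation of a chain of $2n$ translates of $F$ and $F^\dagger$, with $Y^\dagger$ and a translate of $Y$ at its ends. Hence $\|B\|\le\const\,\|F\|_2$ by Theorem~\ref{known}~$iv.)$, with a constant depending on $r$ and on the degree.

We define the form $\wh F$ by $\wh F[r,r]=B$ and abbreviate $F[\alpha,\beta]=\wh F[\alpha,\beta]$. This form does not depend on $r$, its adjoint belongs to $F^\dagger$, and $F\simeq F'$ implies $\wh F=\wh{F'}$. If the $F_i$ are localised in $D_r$ and $\Re(x_{i+1}-x_i)\ge2r$, then the form of $F_1(x_1)\cdots F_n(x_n)$ is the product $\wh F_1(x_1)\cdots\wh F_n(x_n)$.

\section{Boosts}

The rotations induce a local symmetric semigroup on $\cH$ (see \cite{Fr,KL}, and \cite{BJM} for the sphere). Its self-adjoint generator $L$ satisfies $\e^{\theta L}\cV Y=\cV Y_\theta$ for small $|\theta|$, whenever $Y$ is a polynomial with compact support in $\{\Re z>0\}$. These vectors are analytic for $L$ and form a dense $L$-invariant subspace, hence a core. The boosts $U_t=\e^{-itL}$ satisfy
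\begin{equation}\label{boostP}
U_tP_\pm U_t^{-1}=\e^{\pm t}P_\pm\;.
\end{equation}

\begin{lemma}\label{cov}
If $F$ has spin $s$, then $U_t\wh FU_t^{-1}=\e^{st}\wh F$.
\end{lemma}

\begin{proof}
Let $F$ be localised in $D_r$, and let $Y,Y'$ be polynomials in $\{\Re z>2r\}$. Rotation invariance gives $(\cV Y_\theta,\wh F\,\cV Y'_{-\theta})=\e^{is\theta}(\cV Y,\wh F\,\cV Y')$. Differentiating, we find
\begin{equation}\label{comm}
(L\Psi,\wh F\Psi')-(\Psi,\wh FL\Psi')=is\,(\Psi,\wh F\Psi')
\end{equation}
for $\Psi,\Psi'$ in the image of the core under $\e^{-2rH}$. Now $F[r,r]$ is bounded, and $L\e^{-2rH}=\e^{-2rH}(L-2ir(P_+-P_-))$. So \eqref{comm} extends to $\e^{-2rH}{\mathscr D}(L)$. This space contains the vectors of bounded energy in ${\mathscr D}(L)$, which form a $U_t$-invariant set. On them \eqref{comm} can be integrated, and the claim follows by continuity.
\end{proof}

\begin{corollary}[Spin bound]\label{spin}
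Let $F$ be localised in $D_r$ and have spin $s\ge0$. Then $N_F(R)\doteq R^s\|F[R,R]\|$ is non-increasing on $[r,\infty)$, and
\[ \|F[\alpha,\beta]\|=\alpha^{-s}N_F\bigl(\sqrt{\alpha\beta}\,\bigr)\;,\qquad\alpha\beta\ge r^2\;. \]
For $s<0$ the same holds with $|s|$ in place of $s$ and with $\alpha,\beta$ interchanged.
\end{corollary}

\begin{proof}
We have $U_tF[\alpha,\beta]U_t^{-1}=\e^{st}F[\e^t\alpha,\e^{-t}\beta]$. Choose $\e^{2t}=\beta/\alpha$ to obtain the identity. Its left hand side is non-increasing in $\beta$, since $P_-\ge0$.
\end{proof}

\section{Bounds on products}

\begin{lemma}\label{product}
For every compact set of configurations $(x_1,\dots,x_n)$ of distinct points in $\overline{D_1}$ there is a $d>0$ with the following property. If the $F_i$ have definite spin and are localised in $D_{dR}$, then
\[ \Bigl\|\Bigl(\prod_iF_i(Rx_i)\Bigr)[4R,4R]\Bigr\|\le\prod_i\|F_i[dR,dR]\|\;. \]
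\end{lemma}

\begin{proof}
In \eqref{chain} we now have a chain of clusters, with centres spaced by $8R$ along the real axis. Choose a direction, at an angle less than $\pi/4$ to this axis, in which the projections of the $x_i$ are at least $2d$ apart, and likewise those of the $-\bar x_i$. This is possible with a uniform $d\le1$. Take this direction as the Euclidean time. Each $F_i$ changes only by a phase, and the chain becomes a product of the operators $F_i[dR,dR]$, their adjoints, and contractions. The variable $Y$ and a fixed number of neighbouring clusters are absorbed into the vectors at the two ends. The norms of these vectors do not depend on the length of the chain, so they drop out of \eqref{chain}.
\end{proof}

Our second bound is the chessboard estimate \cite[Theorem 4.1]{FILS} for a dihedral group. It is the Euclidean form of the H\"older inequality for KMS states (compare \cite{JR}), and it holds for every Euclidean invariant, reflection positive functional.

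\begin{lemma}[Fr\"ohlich, Israel, Lieb and Simon]\label{dihedral}
Divide the plane into $2n$ congruent sectors with a common apex, and let $F_i$ be localised in the $i$-th sector. Let $F_i^\sharp$ be the product of the $2n$ images of $F_i$ under successive reflections in the boundary rays, each reflection being combined with complex conjugation. Then
$|\langle F_1\cdots F_{2n}\rangle|\le\prod_i\langle F_i^\sharp\rangle^{1/2n}$.
\end{lemma}

Any finite set of distinct points can be placed in the interiors of distinct sectors, by choosing a generic apex and $n$ large.

\chapter{The Stress-Energy Tensor}

\section{Definition}

A superscript $\kappa$ indicates convolution with a radial mollifier $\delta^\kappa\ge0$ of width $\kappa$. The kernel $(\partial k^\kappa_\epsilon)^2$ is $O(|z|^{-2})$, uniformly in $\kappa$, and its angular mean vanishes. It therefore converges as $\kappa\to0$ to a principal value distribution $(\partial k_\epsilon)^2$. For $g\in C_0^\infty$ set
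\[ T_\epsilon(g)\doteq-2\pi\int g(x)\,\bigl(\partial\Phi_\epsilon(x)\bigr)^2\dd x+2\pi V''\bigl(g*(\partial k_\epsilon)^2\bigr)\;. \]

\begin{lemma}\label{Tdef}
If $X$ is localised at distance greater than $\epsilon/4$ from ${\rm supp}\,g$, then
\[ \langle T_\epsilon(g)X\rangle=-2\pi\lim_{\kappa\to0}\int g(x)\,\bigl\langle(\partial\varphi^\kappa(x))^2X\bigr\rangle\,\dd x\;. \]
In particular, $T_\epsilon(g)\simeq T_{\epsilon'}(g)$.
\end{lemma}

\begin{proof}
Apply \eqref{ibp} to both factors $\partial\varphi^\kappa(x)$ in turn. The derivatives do not act on $X$, and the two constant terms which arise vanish by rotation symmetry. What remains is $(\partial\Phi^\kappa_\epsilon)^2-(\partial k^\kappa_\epsilon)^2*V''$. Now use \eqref{graph}.
\end{proof}

Let $W=V+\frac12\varphi^2$ and $\Theta\doteq\pi W+\frac18W''$. Fix a radial $f\in C_0^\infty(D_{1/4})$ with $f\ge0$ and $\int f=1$, put $f_\epsilon=\epsilon^{-2}f(\cdot/\epsilon)$, and define
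\[ \cT_\epsilon\doteq T_\epsilon(f_\epsilon)\;,\qquad\vartheta_\epsilon\doteq\Theta(f_\epsilon)\;,\qquad\cT\doteq\cT_1\;. \]
The first two are local variables in $D_{\epsilon/2}$, invariant under $\dagger$, of spin $2$ and $0$. The complex conjugate $\bar\cT$ has spin $-2$. By Corollary~\ref{spin},
\begin{equation}\label{Tbound}
\|\cT[R,R]\|+\|\bar\cT[R,R]\|\le\const\,R^{-2}\;,\qquad R\ge1\;.
\end{equation}

\section{Ward identities}

For $\xi\in C_0^\infty$ let $\delta_\xi$ be the derivation on polynomials given by $\delta_\xi\varphi=\xi\,\partial\varphi$.

\begin{proposition}\label{ward0}
If $X$ is a polynomial localised at distance greater than $1/4$ from ${\rm supp}\,\db\xi$, then
$\langle\delta_\xi X\rangle=-\frac1\pi\langle[T_1(\db\xi)+\Theta(\partial\xi)]X\rangle$.
\end{proposition}

\begin{proof}
Use Theorem~\ref{known}~$iii.)$ with $F=X\partial\varphi^\kappa(x)$ and $u=\delta^\kappa(x-\cdot)$. Note that $\nabla_u\partial\varphi^\kappa(x)=0$. Integration against $\xi(x)$ gives
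\[ \langle\delta_\xi X\rangle=\lim_{\kappa\to0}\Bigl\langle X\int\xi\,\partial\varphi^\kappa\,\bigl(-\Delta\varphi^\kappa+\delta^\kappa*W'\bigr)\Bigr\rangle\;. \]
Since $\partial\varphi^\kappa\Delta\varphi^\kappa=2\db(\partial\varphi^\kappa)^2$, the first term tends to $-\frac1\pi\langle T_1(\db\xi)X\rangle$.

In the second term apply \eqref{ibp} to $\partial\varphi^\kappa(x)$. If the derivative acts on $W'(y)$, we obtain $W''(y)$, integrated against
\[ \int\xi(y+z)\,\delta^\kappa(z)\,\partial k^\kappa(z)\,\dd z\;\longrightarrow\;-\tfrac1{8\pi}\partial\xi(y)\;. \]
Here we have expanded $\xi$ to first order, and used that $-4\pi z\,\partial k^\kappa(z)$ equals, up to $o(1)$, the mass of $\delta^\kappa$ in $D_{|z|}$. By \eqref{graph}, the other contributions tend to
\[ \int\xi(x)\,\bigl\langle W'(x)\bigl[X\,\partial\Phi(x)+\nabla_{\partial k(x-\cdot)}X\bigr]\bigr\rangle\,\dd x\;. \]
The same expression results if \eqref{ibp} is applied to $\langle X\int\xi\,\partial\varphi^\kappa\,{:}W'(\varphi^\kappa){:}\,\rangle$, where the self-contraction vanishes by symmetry. As $\partial\varphi^\kappa\,{:}W'(\varphi^\kappa){:}=\partial\,{:}W(\varphi^\kappa){:}\,$, it equals $-\langle W(\partial\xi)X\rangle$.
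\end{proof}

Taking $\xi=f$ and $X$ outside $D_1$, we obtain the \emph{conservation laws}
\begin{equation}\label{cons}
[P_-,\wh\cT]+[P_+,\wh\vartheta_1]=0\;,\qquad[P_+,\wh{\bar\cT}]+[P_-,\wh\vartheta_1]=0\;.
\end{equation}

\begin{corollary}\label{ward}
Let $F$ be localised in $D_r$ and have spin $s$. Let $\zeta\in C_0^\infty(D_\varrho)$ be equal to $\bar z$, to $-z$ or to $z\bar z$ on $D_{r+1}$. Then, for local variables $X$ outside $y+D_{\varrho+1}$,
\[ -\frac1\pi\int\Bigl\langle\bigl[\db^2\zeta(x)\,\cT(y+x)-\partial^2\zeta(x)\,\bar\cT(y+x)\bigr]F(y)X\Bigr\rangle\,\dd x \]
equals $\partial_y\langle F(y)X\rangle$, $\db_y\langle F(y)X\rangle$ or $s\langle F(y)X\rangle$, respectively.
\end{corollary}

\begin{proof}
Let $y=0$, $\xi=\db\zeta*f$ and $\xi'=-\partial\zeta*f$. Add Proposition~\ref{ward0} and its complex conjugate version for $\xi'\db$. The trace $\Theta$ drops out, because $\partial\xi+\db\xi'=0$. On $D_r$ the vector field $\xi\partial+\xi'\db$ equals $\partial$, $\db$ or $z\partial-\bar z\db$. This proves the claim for polynomials. In general approximate $F$ by polynomials of spin $s$, and $X$ by polynomials. The integrals converge locally uniformly in $y$.
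\end{proof}

\section{Short distances}

\begin{lemma}\label{uv}
Let $\ell=|\log\epsilon|$. There is a constant $b_0>0$ such that, as $\epsilon\to0$,
\[ \bigl\|\bigl(32\epsilon^4\,\cT_\epsilon(-\epsilon)\cT_\epsilon(\epsilon)-1\bigr)[1,1]\bigr\|\to0\;,\qquad\bigl\|\bigl(\ell^{-4}\vartheta_\epsilon(-\epsilon)\vartheta_\epsilon(\epsilon)-b_0\bigr)[1,1]\bigr\|\to0\;. \]
\end{lemma}

\begin{proof}
It suffices to show that both variables are equivalent to local variables in $D_1$, of bounded degree, whose norms $\|\cdot\|_2$ tend to zero.

Let $B=\epsilon\,\partial\rho_\epsilon*\varphi$, so that $\|B(x)\|_2=O(\ell)$. By \eqref{graph}, $\epsilon^2\cT_\epsilon$ differs from $-2\pi\int f_\epsilon B^2$ by a positive power of $\epsilon$ in norm. Expand $B(x)^2B(y)^2$ in Wick monomials. Self-contractions vanish by symmetry. As $\rho_\epsilon*C=C-k_\epsilon$, the contraction of $B(x)$ with $B(y)$ is
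\[ \epsilon^2\partial_x\partial_yC(x-y)=-\frac{\epsilon^2}{4\pi(x-y)^2}+o(1) \]
for the points which occur. By the mean value property, the constant term of $32\epsilon^4\cT_\epsilon(-\epsilon)\cT_\epsilon(\epsilon)$ therefore tends to $32\cdot8\pi^2\cdot(16\pi)^{-2}=1$. In every other monomial we use \eqref{wickibp} to replace one factor $B(x)$ by $\epsilon\,\rho_\epsilon*\partial\Phi(x)$, whose norm is $O(\epsilon\ell)$.

Similarly, $\Theta(x)\Theta(y)$ is a combination of terms $C(x-y)^n\,{:}\varphi(x)^i\varphi(y)^{i'}{:}$ with $i,i'\le4-n$. The constant terms sum to $b_0\ell^4+O(\ell^3)$, where $b_0=24\pi^2\lambda^2/(2\pi)^4$. In the other terms replace one field by $\Phi$, using \eqref{wickibp} and \eqref{graph}. In the second moment of the result at most $i+i'-1$ new lines join two points integrated at scale $\epsilon$, and each contributes $O(\ell)$. The remaining lines end at a vertex integrated against $k$ or $\rho_1$, and contribute $O(1)$. So the norm is $O(\ell^{\,n+(i+i'-1)/2})=O(\ell^{7/2})$.
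\end{proof}

The next result is a version of the $c$-theorem in its spectral form \cite{Za,CFL}. We need it for all states of low energy, not only for the vacuum.

\begin{proposition}\label{cbound}
Let $a_n\in[a_c,a_c+1]$, and let $\Psi_n$ be unit vectors in the corresponding Hilbert spaces, with energy at most $e_n\to0$. If $\beta_n\to\infty$, then
\[ \limsup_{n\to\infty}\;32\,\bigl\|\e^{-P_+-\beta_nP_-}\wh\cT\,\Psi_n\bigr\|^2<1\;. \]
\end{proposition}

\begin{proof}
Pass to a subsequence which realises the upper limit, and let $\epsilon$ run through the powers of $1/2$. For $F$ localised in $D_r$, the spectral measures of $\wh F\Psi_n$ integrate $\e^{-2r(p+q)}$ to a bounded quantity. We may assume that they have a vague limit $\nu_F$ for the countably many $F$ used below. Since $e_n\to0$, smearing $F(z)$ with $f_\epsilon$ multiplies $\nu_F$ by the square of
\[ \wt f_\epsilon(p,q)=\int f_\epsilon(z)\,\e^{-zp-\bar zq}\,\dd z=\int f_\epsilon(z)\,I_0\bigl(2|z|\sqrt{pq}\,\bigr)\,\dd z\ge1\;, \]
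where $I_0$ is the modified Bessel function. This factor is $1$ if $pq=0$. By Lemma~\ref{Tdef} there are thus Radon measures $\nu,\bar\nu,\nu'$, independent of $\epsilon$, whose products with $\wt f_\epsilon^{\,2}$ are the measures of $\cT_\epsilon,\bar\cT_\epsilon,\vartheta_\epsilon$. From \eqref{cons},
\begin{equation}\label{measures}
q^2\nu=p^2\nu'\;,\qquad p^2\bar\nu=q^2\nu'\;.
\end{equation}

For $\e^t=\epsilon$ we have $\|\e^{-P_+-\epsilon^2P_-}\wh\cT_\epsilon\Psi_n\|=\epsilon^2\|\e^{-\epsilon H}\wh\cT_\epsilon U_t\Psi_n\|$, and the energy of $U_t\Psi_n$ still tends to zero as $n\to\infty$. Lemma~\ref{uv} therefore gives $32\int\e^{-2p-2\epsilon^2q}\dd\nu\le1+o(1)$ as $\epsilon\to0$. Thus $32\int\e^{-2p}\dd\nu\le1$.

Replacing $\beta_n$ by a constant, which we then let grow, we see that the upper limit in question is at most $32\int_{q=0}\e^{-2p}\dd\nu$. If it were equal to $1$, then $\nu$ would be carried by $\{q=0\}$. By the first identity in \eqref{measures}, $\nu'$ would be carried by $\{p=0\}$, and by the second one it would be carried by the origin. Then $\lim_n\|\e^{-\epsilon H}\wh\vartheta_\epsilon\Psi_n\|^2=\nu'(\{0\})$ for all $\epsilon$. But by Lemma~\ref{uv} this quantity grows like $b_0\ell^4$.
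\end{proof}

\part{Scaling Limits}

\chapter{Chiral Fields}

\section{The chiral limit}

We now compress the fields to $\ker P_-$, a subspace familiar from Buchholz's collision theory for waves \cite{Bu}. The construction will be used twice, so we list its ingredients.

\begin{definition}\label{system}
A \emph{scaling system} consists of a Hilbert space with commuting operators $P_\pm\ge0$, unitaries $U_t$ satisfying \eqref{boostP}, and forms $T,\bar T$ and (possibly) $j$ of spin $2,-2,1$ in the sense of Lemma~\ref{cov}. The forms $T$ and $j$ are symmetric. In addition, products $O_1(x_1)\cdots O_n(x_n)$ of these forms are given whenever the mutual distances exceed some $R_0\ge0$. We require that
\begin{itemize}
\item[$i.)$] they are invariant under permutations of the factors, and they equal the operator products if $\Re(x_{i+1}-x_i)>R_0$;
\item[$ii.)$] $\bigl\|\bigl(\prod_ib^{|s_i|}O_i(bx_i)\bigr)[4b,4b]\bigr\|$ is bounded as $b\to\infty$, locally uniformly in the distinct points $x_i\in\overline{D_1}$;
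\item[$iii.)$] they satisfy the Ward identities of Corollary~\ref{ward}.
\end{itemize}
\end{definition}

By Lemma~\ref{product} and \eqref{Tbound}, $\wh\cT$ and $\wh{\bar\cT}$ form a scaling system on $\cH$. Whenever $T(z)$ is holomorphic, we write
\[ (L_nA)(x)\doteq\frac1{2\pi i}\oint_x(z-x)^{n+1}\,T(z)A(x)\,\dd z\;. \]

\begin{lemma}\label{chiral}
In a scaling system let $E$ be the projection onto $\ker P_-$, and let $O^\circ=EOE$ for $O\in\{T,j\}$. The operator products $O^\circ_1(x_1)\cdots O^\circ_n(x_n)$, $\Re x_1<\dots<\Re x_n$, extend to holomorphic functions of distinct points, invariant under permutations of the factors. Locally uniformly in the distinct points $x_i\in\overline{D_1}$,
\begin{equation}\label{scale}
\Bigl\|\e^{-4\varrho P_+}\prod_iO_i^\circ(\varrho x_i)\;\e^{-4\varrho P_+}\Bigr\|\le\const\,\varrho^{-\sum s_i}\qquad\forall\varrho>0\;.
\end{equation}
Moreover, the modes of $T^\circ$ satisfy $L_{-1}O^\circ=\partial O^\circ$ and $L_0O^\circ=sO^\circ$.
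\end{lemma}

\begin{proof}
With $\e^t=1/b$, set
\[ \Pi_b(x)\doteq E\,U_t\Bigl(\prod_ib^{|s_i|}O_i(bx_i)\Bigr)U_t^{-1}E\;, \]
where factors $\bar T$ are allowed. As $U_t\e^{-4bH}U_t^{-1}=\e^{-4P_+-4b^2P_-}$, property $ii.)$ shows that $\Pi_b$ obeys \eqref{scale}, with $|s_i|$ in place of $s_i$, for large $b$. The Ward identities express its derivatives by integrals of products with one more factor. So the $\Pi_b$ are equicontinuous.

Let the real parts be increasing, and suppose first that no $\bar T$ occurs. Then the powers of $b$ cancel, and between two neighbouring forms stands $\e^{-yP_+-b^2\bar yP_-}$ with $\Re y>0$. Split off on either side a fixed factor $\e^{-\alpha P_+-\beta P_-}$, with $2\alpha<\Re y$ and with $\beta$ so large that $O[\alpha,\beta]$ is bounded. The remainder converges strongly to $E\e^{-(y-2\alpha)P_+}$, and its adjoint converges as well. Hence $\Pi_b\to\prod O_i^\circ(x_i)$. By equicontinuity, $\Pi_b$ converges weakly at all configurations. The limit is continuous, and holomorphic where the real parts are distinct. By Morera's theorem it is holomorphic everywhere.

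If exactly one $\bar T$ occurs, it appears in the form $b^4\bar T[\alpha,\alpha b^2]$. These operators are uniformly bounded, since $\|\bar T[\alpha,\beta]\|\le\const\,\beta^{-2}$. The same bound shows that $E\bar TE=0$. As $\e^{-\alpha b^2P_-/2}\to E$ strongly, they tend to zero weakly, and so does $\Pi_b$. Thus $\bar T$ drops out of the Ward identities in the limit. Stokes' theorem turns the remaining integral into a contour integral, which gives the last assertion.
\end{proof}

\section{Operator product expansions}

We drop the superscript $\circ$. A \emph{chiral field} is $T$, $j$, or an iterated Laurent coefficient of their products. The \emph{weights} of $T$ and $j$ are $2$ and $1$. The coefficient of $z^{-n}$ in $A(z)A'(0)$ has the sum of the two weights, minus $n$. Since the contours can be scaled, \eqref{scale} holds for all chiral fields, with the weights in place of the $s_i$. The following lemma adapts the argument of L\"uscher and Mack \cite{LM} to a setting without a vacuum vector.

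\begin{lemma}\label{LM}
Let $A$ be a chiral field.
\begin{itemize}
\item[$i.)$] If its weight is negative, then $A=0$.
\item[$ii.)$] If $A^*=\pm A$ and $A(z)A(0)$ has no pole, then $A(z)$ does not depend on $z$.
\item[$iii.)$] If $A^*=\pm A$ has weight zero, then $A$ is \emph{central}: it is a bounded operator which commutes with $P_+$ and with all chiral fields.
\end{itemize}
\end{lemma}

\begin{proof}
For $i.)$, and for the boundedness in $iii.)$, let $\varrho\to0$ in \eqref{scale}.

For $ii.)$ put $A_g=\int g(y)A(iy)\,\dd y$, where the Fourier transform of $g$ lies in $C_0^\infty$. These operators preserve the set of vectors of bounded energy. By \eqref{scale}, the two orderings of $A(z)A(z')$ have tempered boundary values on the imaginary axis. They agree, since there is no pole. Hence all $A_g$ commute, and $\|A_g\Psi\|=\|A_g^*\Psi\|$. It follows that $A_g^2\Psi=0$ implies $A_g^*A_g\Psi=0$, and thus $A_g\Psi=0$. If $A_g$ lowers the energy by a positive amount, each $\Psi$ is annihilated by some power of $A_g$. So $A_g=0$ and $A_g^*=0$. The bounded functions $y\mapsto(\Psi,A(iy)\Psi')$ therefore have Fourier transforms supported at the origin, and are constant.

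In case $iii.)$, $A(z)A(0)$ has no pole by $i.)$, so $A(z)=A$ by $ii.)$. The holomorphic function $A(z)A'(0)$ equals $AA'$ for $\Re z<0$ and $A'A$ for $\Re z>0$. Hence these two forms coincide.
\end{proof}

Combining Lemmas~\ref{chiral} and \ref{LM}, we obtain the singular parts
\begin{align}
T(z)T(x)&\sim\frac{Z/2}{(z-x)^4}+\frac{2T(x)}{(z-x)^2}+\frac{\partial T(x)}{z-x}\;,\label{TT}\\
T(z)j(x)&\sim\frac{Q}{(z-x)^3}+\frac{j(x)}{(z-x)^2}+\frac{\partial j(x)}{z-x}\;,\qquad j(z)j(x)\sim\frac{K}{(z-x)^2}\;,\label{Tj}
\end{align}
with central operators $Z=Z^*$, $Q=-Q^*$ and $K=K^*$. The third order pole in $TT$ and the simple pole in $jj$ are excluded by the symmetry in $z$ and $x$. For $\Psi\in\ker P_-$ of bounded energy,
\begin{equation}\label{Z}
(\Psi,Z\Psi)=\lim_{\alpha\to0}\,32\,\alpha^4\,\bigl\|\e^{-\alpha P_+}T\,\e^{\alpha P_+}\Psi\bigr\|^2\;.
\end{equation}

\begin{lemma}\label{sugawara}
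If the chiral field $j$ is not zero, there is a unit vector $\Psi\in\ker P_-$ of bounded energy with $(\Psi,Z\Psi)\ge1$.
\end{lemma}

\begin{proof}
If $K=0$, then $j(x)$ is constant by Lemma~\ref{LM}~$ii.)$. Then $T(z)j(x)$ does not depend on $x$, and the double pole in \eqref{Tj} gives $j=0$. So $K\ne0$.

The rest is the coset argument of \cite{GKO}. Let $B(0)=\frac1{2\pi i}\oint j(x)j(0)\,x^{-1}\dd x$, a symmetric chiral field. Moving the contour of $L_2$ across $x$ replaces $j(x)$ by $3xQ+3x^2j(x)+x^3\partial j(x)$. Since $L_2j=0$, we find
\[ L_2B=\frac1{2\pi i}\oint x\,j(x)j(0)\,\dd x=K\;. \]
By \eqref{Tj}, $B(z)j(x)\sim2K[(z-x)^{-2}j(x)+(z-x)^{-1}\partial j(x)]$. The same computation then shows that the fourth order pole of $B(z)B(0)$ has the coefficient $2K^2$. For $S=2KT-B$ the coefficient of $z^{-4}$ in $S(z)S(0)$ is therefore
\[ 2K^2Z-4K^2+2K^2=2K^2(Z-1)\;. \]
It is non-negative, as $S(-\alpha)S(\alpha)\ge0$ for $\alpha>0$. Choose $\Psi$ in the range of $K$.
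\end{proof}

\section{The absence of currents}

\begin{theorem}\label{nocurrent}
For every $r>0$ there is an $M>\max(1,r)$ with the following property. If $a\in[a_c,a_c+1]$ and $J=J^\dagger$ is a local variable of spin one in $D_r$, then
\[ N_J(MR)\le\tfrac12N_J(R)\qquad\forall R\ge M\;. \]
\end{theorem}

\begin{proof}
If the claim fails for every $M=n^2$, there are $a_n$, $J_n$ and $R_n\ge n^3$ with
\[ N_{J_n}(R_n/n)=1\;,\qquad N_{J_n}(nR_n)>\tfrac12\;. \]
We proceed in three steps.

\smallskip\noindent$i.)$ Form an ultraproduct of the corresponding Hilbert spaces. The contractions $\e^{-R_n(zP_++wP_-)}$, $\Re z,\Re w>0$, define on it a holomorphic semigroup, self-adjoint for real $z,w$. On the closed span $\cK$ of its ranges this semigroup is strongly continuous. It is thus generated by commuting non-negative operators, again denoted by $P_\pm$. The boosts pass to $\cK$; their continuity in $t$ is not needed.

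Consider products of $R_n^2\cT(R_nx)$, $R_n^2\bar\cT(R_nx)$ and $R_nJ_n(R_nx)$ at distinct points. We have $R_n\|J_n[dR_n,dR_n]\|\le1/d$ for $d\ge1/n$. By Lemma~\ref{product} and \eqref{Tbound} the damped products are uniformly bounded, and by Corollary~\ref{ward} they are equicontinuous. Their limits form a scaling system $T,\bar T,j$ on $\cK$, with $R_0=0$.

\smallskip\noindent$ii.)$ The operators $\e^{-(n^2-1)R_nP_-}$ define a self-adjoint contraction $D$ on $\cK$. Its range lies in $\ker P_-$, because $\|(1-\e^{-R_nP_-})\e^{-(n^2-1)R_nP_-}\|\to0$. By Corollary~\ref{spin},
\[ \|D\,j[1,1]\,D\|=\lim R_n\|J_n[R_n,n^2R_n]\|=\lim N_{J_n}(nR_n)\ge\tfrac12\;. \]
Hence $EjE\ne0$. Lemma~\ref{sugawara} provides a unit vector $\Psi\in\ker P_-$, of energy less than some $e$, with $(\Psi,Z\Psi)\ge1$.

\smallskip\noindent$iii.)$ Fix $\alpha>0$, and represent $\e^{\alpha P_+}\Psi$ by a sequence $\Psi_n$ with spectral support in $\{R_np\le e,\;R_nq\le1\}$. With $\e^t=1/(\alpha R_n)$,
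\begin{align*}
\alpha^2\bigl\|\e^{-\alpha P_+}ET\e^{\alpha P_+}\Psi\bigr\|&\le\lim\,(\alpha R_n)^2\bigl\|\e^{-\alpha R_nP_+-R_nP_-}\wh\cT\,\Psi_n\bigr\|\\
&=\lim\,\bigl\|\e^{-P_+-\alpha R_n^2P_-}\wh\cT\,U_t\Psi_n\bigr\|\;.
\end{align*}
The energy of $U_t\Psi_n$ is at most $\alpha e+1/(\alpha R_n^2)$. Let $\alpha\to0$, and choose $n=n(\alpha)$ sufficiently large along the ultrafilter. Then this energy tends to zero, $\alpha R_n^2\to\infty$ and $\|\Psi_n\|\to1$. In view of \eqref{Z}, the resulting sequence contradicts Proposition~\ref{cbound}.
\end{proof}

\begin{corollary}\label{decay}
There is a $\delta>0$ such that $G(r)\le\const\,r^{-\delta}$ for $r\ge1$ and $a\in[a_c,a_c+1]$. In particular, the vacuum at the critical point is unique.
\end{corollary}

\begin{proof}
For $J=i\partial\Phi(0)$, Theorem~\ref{nocurrent} gives $N_J(R)^2\le\const\,R^{-\delta}$, uniformly in $a$. Write $G(z)=\int\e^{-zp-\bar zq}\dd\nu_\varphi$ for $\Re z>0$. The measure $\nu_\varphi$ is symmetric in $p$ and $q$. Hence, for $R\ge1/2$,
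\[ G''(2R)\le4\int p^2\e^{-2R(p+q)}\dd\nu_\varphi=4\|\e^{-RH}\wh J\,\Omega\|^2\le\const\,R^{-2-\delta}\;. \]
If $a>a_c$, then $G$ is convex and integrable, so $G$ and $G'$ vanish at infinity. Integrate twice and let $a\downarrow a_c$. Uniqueness follows from Theorem~\ref{known}~$i.)$.
\end{proof}

\begin{corollary}\label{vir}
Let $a=a_c$. The correlation functions of $R^2\cT(Rz)$ converge, as $R\to\infty$, to holomorphic functions. They satisfy \eqref{TT} with a number $c<1$ in place of $Z$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{chiral} to the scaling system on $\cH$. As $\Omega$ is boost invariant, the correlation functions equal $(\Omega,\Pi_R\,\Omega)$. The vector $Z\Omega$ is translation invariant, hence equal to $c\,\Omega$. By \eqref{Z} and Lemma~\ref{cov}, $c=32\|\e^{-P_+}E\,\wh\cT\Omega\|^2$. So $c<1$ by Proposition~\ref{cbound}.
\end{proof}

\chapter{The $\varphi^4_2$ Model at its Critical Point}

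\section{Compactness}

From now on $a=a_c$. Fix an irrational $\gamma\in(2,3)$. We call $R\ge1$ \emph{regular} if $r^\gamma G(r)\le R^\gamma G(R)$ for $1\le r\le R$. Since $\chi(a_c)=\infty$, the function $r^\gamma G(r)$ is unbounded, and there are arbitrarily large regular scales. Set
\[ \sigma_R(x)\doteq G(R)^{-1/2}\,\Phi(Rx)\;,\qquad T_R(x)\doteq R^2\,\cT(Rx)\;. \]

\begin{proposition}\label{compact}
Every sequence of regular scales $R\to\infty$ has a subsequence along which all correlation functions of $\sigma_R,T_R,\bar T_R$ converge at distinct points, locally uniformly with all derivatives. We write the limits as correlation functions of fields $\sigma,T,\bar T$. If $n$ of the $O_i$ are equal to $\sigma$ and $n'$ to $T$ or $\bar T$, then, locally uniformly in the distinct points $x_i$,
\begin{equation}\label{limitbound}
\Bigl|\Bigl\langle\prod_iO_i(rx_i)\Bigr\rangle\Bigr|\le\const\,r^{-2n'-\gamma n/2}\;,\qquad0<r\le1\;.
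\end{equation}
\end{proposition}

\begin{proof}
Lemma~\ref{dihedral} bounds a mixed correlation function by correlation functions which contain only $\sigma_R$, or only $T_R$ and $\bar T_R$. The former are controlled by the Gaussian inequality, the monotonicity of $G$ and the regularity of $R$. The latter are controlled by Lemma~\ref{product} and \eqref{Tbound}. This gives \eqref{limitbound} for the approximating functions, as soon as $rR$ is large. By Corollary~\ref{ward} and induction, all derivatives are locally bounded too. Apply the Arzel\`a--Ascoli theorem.
\end{proof}

Fix such a limit. It is Euclidean covariant and reflection positive. By a \emph{field} we now mean a linear combination of $1,\sigma,T,\bar T$, their derivatives, and (once holomorphy is known) iterated contour integrals $L_nA$. A field is \emph{zero} if all correlation functions containing it vanish.

\begin{lemma}\label{null}
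Let $A$ be a field of spin $s$, and let $u(r)=\langle A^\dagger(0)A(r)\rangle$, $r>0$. Suppose that $u$ vanishes at some point, or that $r^{2|s|}u(r)\to0$ as $r\to0$. Then $A$ is zero.
\end{lemma}

\begin{proof}
By reflection positivity, $u\ge0$ and $u(\frac{r+r'}2)^2\le u(r)u(r')$. So in the first case $u\equiv0$. By rotation covariance, $\langle A^\dagger(0)A(z)\rangle=u(|z|)(\bar z/z)^s$. The inequalities $P_\pm\ge0$ pass to the limit, and say that $\partial$ and $\db$ of this function are non-positive at $z=r$. This means $\frac12u'\mp su/r\le0$. Thus $r^{2|s|}u$ is non-increasing, and $u\equiv0$ in the second case too.

By the Schwarz inequality, a correlation function now vanishes whenever a line separates $A$ from the other factors. This applies to $\langle A^\sharp\rangle$, whose points lie on a circle. Lemma~\ref{dihedral} completes the proof.
\end{proof}

\section{The conformal Ward identities}

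\begin{proposition}\label{ope}
The field $T$ is holomorphic and satisfies \eqref{TT} with $Z=c$. Thus the $L_n$ represent the Virasoro algebra of central charge $c$ on the fields. Moreover, $L_{-1}\sigma=\partial\sigma$ and $L_n\sigma=0$ for $n\ge1$.
\end{proposition}

\begin{proof}
By Corollary~\ref{vir}, the two-point function of $\db T$ vanishes. So $\db T$ is zero, and $\partial\bar T$ as well. The same argument applies to $L_{-1}T-\partial T$, $L_0T-2T$, $L_1T$, $L_2T-c/2$ and $L_nT$, $n\ge3$. The Virasoro relations follow by the usual deformation of contours. Corollary~\ref{ward} and Stokes' theorem give $L_{-1}\sigma=\partial\sigma$.

The field $L_n\sigma$ has spin $-n$. With contours of radius $r/4$, \eqref{limitbound} shows that its two-point function is $O(r^{2n-\gamma})$ as $r\to0$. Since $4n>\gamma$ for $n\ge1$, Lemma~\ref{null} applies.
\end{proof}

Splitting the contour shows that $L_{-1}A=\partial A$ also holds for every $A$ obtained from $\sigma$ by applying the $L_n$.

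\begin{proposition}\label{infinity}
If $X$ is a product of fields $\sigma$ and $T$, then $\langle X\,T(z)\rangle=O(z^{-4})$ as $z\to\infty$.
\end{proposition}

\begin{proof}
Let $X_R$ be the corresponding product of $\sigma_R$ and $T_R$. It is a local variable in $D_{\varrho R}$, for a fixed large $\varrho$. Let $Y_R=\frac1{2\pi}\int\e^{-is\theta}(X_R)_\theta\,\dd\theta$ be its component of spin $s$. Up to a constant, the Laurent coefficient of $z^{-2-s}$ at infinity is the limit of
\[ R^2\langle Y_R\,\cT(2\varrho R)\rangle=\bigl(\e^{-\varrho RH}\wh{Y}_R^{\,*}\Omega\,,\;R^2\e^{-\varrho RH}\wh\cT\,\Omega\bigr)\;. \]
The first vector is bounded in $R$, by Proposition~\ref{compact}. For the second one a boost gives
\[ R^2\bigl\|(1-E)\e^{-\varrho RH}\wh\cT\,\Omega\bigr\|=\varrho^{-2}\bigl\|(1-E)\e^{-P_+-\varrho^2R^2P_-}\wh\cT\,\Omega\bigr\|\to0\;. \]
It remains to show that $\ker P_-$ does not contribute, for fixed $R$ and $s\le1$.

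If $s<0$, then $E\wh Y_R^{\,*}\Omega=0$ by Corollary~\ref{spin}, letting $\beta\to\infty$. If $s=1$, the same follows from Corollary~\ref{spin} and Theorem~\ref{nocurrent}, applied to $Y_R+Y_R^\dagger$ and $i(Y_R-Y_R^\dagger)$. If $s=0$, the spectral measure of $E\wh Y_R^{\,*}\Omega$ is a dilation invariant Radon measure on $\{p\ge0\}$. So it is carried by $p=0$, where $\wh\cT\,\Omega$ has no weight by \eqref{Tbound}.
\end{proof}

\section{A unitary representation of the Virasoro algebra}

\begin{theorem}[Friedan, Qiu and Shenker \cite{FQS}]\label{fqs}
Let $c<1$ and $h\in\mathbb R$. If the Hermitian form of the Verma module with central charge $c$ and lowest weight $h$ is positive semi-definite, then there are integers $m\ge2$ and $1\le l\le k\le m-1$ such that
\begin{equation}\label{kac}
c=1-\frac6{m(m+1)}\;,\qquad h=\frac{\bigl((m+1)k-ml\bigr)^2-1}{4m(m+1)}\;.
\end{equation}
\end{theorem}

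We do not know yet that $\sigma$ is an eigenvector of $L_0$. Let $g(r)=\langle\sigma(0)\sigma(r)\rangle$, so that $g(1)=1$.

\begin{proposition}\label{sum}
The number $c$ is of the form \eqref{kac}, and $g(r)=\sum_hg_h\,r^{-4h}$ with $g_h\ge0$. The sum runs over the finitely many weights \eqref{kac}.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the space of fields generated from $\sigma$ by the $L_n$. Equip it with the positive semi-definite form $(A,A')=\langle A^\dagger(-1)A'(1)\rangle$, and define
\[ (\wt L_nA)(1)\doteq\frac1{2\pi i}\oint_1\xi_n(z)\,T(z)A(1)\,\dd z\;,\qquad\xi_n(z)=\frac{z^2-1}2\Bigl(\frac{z-1}{z+1}\Bigr)^n. \]
The $\xi_n\partial_z$ are the vector fields $w^{n+1}\partial_w$ in the M\"obius coordinate $w=\frac{z-1}{z+1}$. So the $\wt L_n$ satisfy the Virasoro relations with the same $c$. Each $\wt L_n$ is a non-zero multiple of $L_n$ plus higher modes, and $\wt L_0=L_0+\frac12L_1$.

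Since $\overline{\xi_n(z)}=\xi_{-n}(-\bar z)$, reflection turns $\frac1{2\pi i}\oint_1\xi_nT$ into $-\frac1{2\pi i}\oint_{-1}\xi_{-n}T$. By Proposition~\ref{infinity} there is no residue at infinity. Hence
\[ (\wt L_nA,A')=(A,\wt L_{-n}A')\;. \]

The fields $\sigma_n=L_0^n\sigma=\wt L_0^n\sigma$ have spin zero and are annihilated by the positive modes. So $\langle T(z)\sigma(0)\sigma_n(y)\rangle$ is a rational function of $z$, given by its double poles at $0$ and $y$. The vanishing of its coefficient of $z^{-3}$ at infinity reads
\[ 2y\,\langle\sigma(0)\sigma_{n+1}(y)\rangle+y^2\partial_y\langle\sigma(0)\sigma_n(y)\rangle=0\;. \]
It follows that $(\sigma,\wt L_0^n\sigma)=(-\frac14r\partial_r)^ng(r)|_{r=2}$. These numbers form a positive definite sequence. They are bounded by $\const^{n+1}\,n!$, as $g$ is completely monotone and hence analytic. So they are the moments of a measure $\nu$ on $\mathbb R$ with an exponential moment, and $g(r)=\int(r/2)^{-4h}\dd\nu(h)$ near $r=2$.

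Let $\wt L_{-I}$ run through the ordered monomials in the negative modes at a fixed level. Let $M_{II'}(h)$ be the corresponding Gram matrix of the Verma module, a polynomial in $h$. For polynomials $u_I$,
\[ 0\le\Bigl\|\sum_I\wt L_{-I}\,u_I(\wt L_0)\,\sigma\Bigr\|^2=\int\sum_{I,I'}\overline{u_I(h)}\,M_{II'}(h)\,u_{I'}(h)\;\dd\nu(h)\;. \]
Because of the exponential moment, polynomials are dense in $L^2((1+h^2)^n\nu)$ for every $n$. Hence, for $\nu$-almost every $h$, the Gram matrices of all levels are positive semi-definite. Theorem~\ref{fqs} and the analyticity of $g$ give the claim.
\end{proof}

\section{Conformal covariance}

\begin{theorem}\label{main}
Let $\lambda>0$ and $a=a_c$. There are numbers $c$ and $h$ of the form \eqref{kac}, with $m\ge3$ and $0<h\le1/2$, such that the following holds.
\begin{itemize}
\item[$i.)$] $G(Rx)/G(R)\to|x|^{-4h}$ as $R\to\infty$. In particular, $G(r)=r^{-\eta+o(1)}$ as $r\to\infty$, with $\eta=4h$.
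\item[$ii.)$] Every sequence $R\to\infty$ has a subsequence along which the limits
\[ s_n(x_1,\dots,x_n)=\lim\,G(R)^{-n/2}S_n(Rx_1,\dots,Rx_n)\;,\qquad n\in\mathbb N\;, \]
exist at distinct points, locally uniformly with all derivatives.
\item[$iii.)$] For every such limit and every M\"obius transformation $\omega$ with $\omega(x_i)\ne\infty$,
\[ s_n(x_1,\dots,x_n)=\prod_i|\omega'(x_i)|^{2h}\;s_n\bigl(\omega(x_1),\dots,\omega(x_n)\bigr)\;. \]
\item[$iv.)$] If $\sum_Ib_IL_{-i_1}\cdots L_{-i_t}$ creates a singular vector of positive level in the Verma module for $(c,h)$, then $\sum_Ib_I\mathcal L_{-i_1}\cdots\mathcal L_{-i_t}s_n=0$, where
\[ \mathcal L_{-i}=\sum_{j=2}^n\Bigl[\frac{(i-1)h}{(x_j-x_1)^i}-\frac{\partial_{x_j}}{(x_j-x_1)^{i-1}}\Bigr]\;. \]
\item[$v.)$] The $s_n$ are not the moments of a Gaussian field.
\end{itemize}
\end{theorem}

\begin{proof}
We first show that all large scales are regular. A limit along regular scales satisfies $r^\gamma g(r)\le1$ for $r\le1$. So only exponents $4h\le\gamma$ occur in Proposition~\ref{sum}, and $4h<\gamma$ because $\gamma$ is irrational. Hence $r^\gamma g(r)$ has a strictly positive derivative. By Proposition~\ref{compact}, $r^\gamma G(r)$ is then increasing on $[R,2R]$ for every sufficiently large regular $R$. All scales in $[R,2R]$ are therefore regular, and the argument can be repeated. Statement $ii.)$ now follows from Proposition~\ref{compact}.

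\smallskip\noindent$i.)$ Let $\eta(R)=-RG'(R)/G(R)$. Along a convergent subsequence, $\eta(R)$ tends to the mean of $4h$ with respect to the probability weights $g_h$, and $-R\eta'(R)$ tends to the variance. If the mean is irrational, the variance is positive. So for each irrational $\eta_0$ and all large $R$, the equation $\eta(R)=\eta_0$ implies $\eta'(R)<0$. The bounded function $\eta(R)$ therefore stays eventually on one side of each irrational number, and converges to some $\eta$. Consequently $g(r)=r^{-\eta}$ for every limit, and $\eta=4h$ with $h$ as in \eqref{kac}. Corollary~\ref{decay} gives $h>0$, which excludes $m=2$. Finally, $\chi(a_c)=\infty$ gives $\eta\le2$.

\smallskip\noindent$iii.)$ The measure $\nu$ in the proof of Proposition~\ref{sum} is now concentrated at $h$. So $(L_0-h)\sigma$ has norm zero, and it is zero by Lemma~\ref{null}. Propositions~\ref{ope} and~\ref{infinity} yield
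\begin{equation}\label{cward}
\langle T(z)\sigma(x_1)\cdots\sigma(x_n)\rangle=\sum_i\Bigl[\frac h{(z-x_i)^2}+\frac{\partial_{x_i}}{z-x_i}\Bigr]s_n=O(z^{-4})\;.
\end{equation}
Thus $\sum_i[x_i^{t+1}\partial_{x_i}+(t+1)hx_i^t]\,s_n=0$ for $t=-1,0,1$. As $s_n$ is real, the complex conjugate equations hold too. Together they are the infinitesimal form of $iii.)$. The set of $\omega\in PSL(2,\mathbb C)$ which map no $x_i$ to infinity is connected, so they can be integrated.

\smallskip\noindent$iv.)$ The field $A=\sum_Ib_IL_{-i_1}\cdots L_{-i_t}\sigma$ is annihilated by the $L_n$ with $n\ge1$, hence by the $\wt L_n$ with $n\ge1$. It is an eigenvector of $\wt L_0$ for an eigenvalue different from $h$. So it is orthogonal to $\sigma$ and to all $\wt L_{-I}\sigma$, which span $\mathcal F$. By Lemma~\ref{null}, $A$ is zero. In $\langle A(x_1)\sigma(x_2)\cdots\sigma(x_n)\rangle=0$, move the contours to the points $x_2,\dots,x_n$, as in \cite{BPZ}. By Proposition~\ref{infinity} there is no contribution from infinity.

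\smallskip\noindent$v.)$ Suppose that the $s_n$ are Gaussian. In the Osterwalder--Schrader space of the limit, $\sigma$ then generates a Fock space which reduces the translations. Its one-particle spectral measure is proportional to $(pq)^{2h-1}\dd p\,\dd q$. So the kernel of $P_-$ in this Fock space consists of the multiples of the vacuum. The vector of $T(1)$ lies in $\ker P_-$, since $\db T=0$, and it is orthogonal to the vacuum, since $T$ has non-zero spin. It is therefore orthogonal to the Fock space. But \eqref{cward} gives
\[ \langle T(z)\sigma(x)\sigma(y)\rangle=\frac{h\,(x-y)^2}{(z-x)^2(z-y)^2}\,|x-y|^{-4h}\ne0\;.\qedhere \]
\end{proof}

\begin{remark}
The weight \eqref{kac} has a singular vector at level $kl$ \cite{BPZ}, so $iv.)$ always contains a non-trivial differential equation. The Ising model corresponds to $m=3$ and $k=l=2$. To establish $c=1/2$ for the $\varphi^4_2$ model, it would now suffice to improve the bound $c<1$ of Corollary~\ref{vir} to $c<7/10$.
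\end{remark}

\backmatter

\begin{thebibliography}{ADTW}

\bibitem[ADTW]{ADTW} M.~Aizenman, H.~Duminil-Copin, V.~Tassion and S.~Warzel, \emph{Emergent planarity in two-dimensional Ising models with finite-range interactions}, Invent. Math. 216 (2019).

\bibitem[AGG]{AGG} G.~Antinucci, A.~Giuliani and R.L.~Greenblatt, \emph{Energy correlations of non-integrable Ising models: the scaling limit in the cylinder}, Commun. Math. Phys. 397 (2023).

\bibitem[BJM]{BJM} J.C.A.~Barata, C.D.~J\"akel and J.~Mund, \emph{The ${\mathscr P}(\varphi)_2$ model on the de Sitter space}, arXiv:1311.2905.

\bibitem[BPZ]{BPZ} A.A.~Belavin, A.M.~Polyakov and A.B.~Zamolodchikov, \emph{Infinite conformal symmetry in two-dimensional quantum field theory}, Nucl. Phys. B 241 (1984).

\bibitem[Bu]{Bu} D.~Buchholz, \emph{Collision theory for waves in two dimensions and a characterization of models with trivial $S$-matrix}, Commun. Math. Phys. 45 (1975).

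\bibitem[CFL]{CFL} A.~Cappelli, D.~Friedan and J.I.~Latorre, \emph{$c$-theorem and spectral representation}, Nucl. Phys. B 352 (1991).

\bibitem[CHI]{CHI} D.~Chelkak, C.~Hongler and K.~Izyurov, \emph{Conformal invariance of spin correlations in the planar Ising model}, Ann. of Math. 181 (2015).

\bibitem[FQS]{FQS} D.~Friedan, Z.~Qiu and S.~Shenker, \emph{Details of the non-unitarity proof for highest weight representations of the Virasoro algebra}, Commun. Math. Phys. 107 (1986).

\bibitem[Fr]{Fr} J.~Fr\"ohlich, \emph{Unbounded, symmetric semigroups on a separable Hilbert space are essentially selfadjoint}, Adv. Appl. Math. 1 (1980).

\bibitem[FILS]{FILS} J.~Fr\"ohlich, R.~Israel, E.H.~Lieb and B.~Simon, \emph{Phase transitions and reflection positivity.~I}, Commun. Math. Phys. 62 (1978).

\bibitem[FS]{FS} J.~Fr\"ohlich and B.~Simon, \emph{Pure states for general $P(\phi)_2$ theories: construction, regularity and variational equality}, Ann. of Math. 105 (1977).

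\bibitem[GGM]{GGM} A.~Giuliani, R.L.~Greenblatt and V.~Mastropietro, \emph{The scaling limit of the energy correlations in non-integrable Ising models}, J. Math. Phys. 53 (2012).

\bibitem[GJ1]{GJ74} J.~Glimm and A.~Jaffe, \emph{$\varphi^4_2$ quantum field model in the single-phase region: differentiability of the mass and bounds on critical exponents}, Phys. Rev. D 10 (1974).

\bibitem[GJ2]{GJ} J.~Glimm and A.~Jaffe, \emph{Quantum Physics. A Functional Integral Point of View}, 2nd ed., Springer, 1987.

\bibitem[GJS]{GJS} J.~Glimm, A.~Jaffe and T.~Spencer, \emph{Phase transitions for $\varphi^4_2$ quantum fields}, Commun. Math. Phys. 45 (1975).

\bibitem[GKO]{GKO} P.~Goddard, A.~Kent and D.~Olive, \emph{Virasoro algebras and coset space models}, Phys. Lett. B 152 (1985).

\bibitem[GRS]{GRS} F.~Guerra, L.~Rosen and B.~Simon, \emph{The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics}, Ann. of Math. 101 (1975).

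\bibitem[JR]{JR} C.D.~J\"akel and F.~Robl, \emph{The relativistic KMS condition for the thermal $n$-point functions of the $P(\phi)_2$ model}, arXiv:1103.3609.

\bibitem[KL]{KL} A.~Klein and L.J.~Landau, \emph{Construction of a unique self-adjoint generator for a symmetric local semigroup}, J. Funct. Anal. 44 (1981).

\bibitem[LM]{LM} M.~L\"uscher and G.~Mack, \emph{The energy momentum tensor of critical quantum field theories in $1+1$ dimensions}, manuscript, Hamburg, 1976.

\bibitem[MR]{MR} O.A.~McBryan and J.~Rosen, \emph{Existence of the critical point in $\phi^4$ field theory}, Commun. Math. Phys. 51 (1976).

\bibitem[Ne]{Ne} C.M.~Newman, \emph{Gaussian correlation inequalities for ferromagnets}, Z. Wahrsch. Verw. Gebiete 33 (1975).

\bibitem[Pc]{Pc} J.~Polchinski, \emph{Scale and conformal invariance in quantum field theory}, Nucl. Phys. B 303 (1988).

\bibitem[Po]{Po} A.M.~Polyakov, \emph{Conformal symmetry of critical fluctuations}, JETP Lett. 12 (1970).

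\bibitem[Si]{Si} B.~Simon, \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}, Princeton University Press, 1974.

\bibitem[Za]{Za} A.B.~Zamolodchikov, \emph{``Irreversibility'' of the flux of the renormalization group in a 2D field theory}, JETP Lett. 43 (1986).

\end{thebibliography}

\end{document}
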